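\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\title{Cone-volume measures beyond subspace concentration}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newcommand{\Sn}{{\mathbb S}^{n-1}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Lc}{{\mathcal L}}
\newcommand{\Cc}{{\mathcal C}}
\newcommand{\Tc}{{\mathcal T}}
\newcommand{\D}{{\rm d}}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\pos}{pos}
\DeclareMathOperator{\lin}{lin}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rk}{rk}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}

\begin{document}
\maketitle

\begin{abstract}
Every finite measure on the relevant part of the sphere is the cone-volume measure of a pseudo-cone. For convex bodies, the general existence theorems require that no essential subspace carries more than its share of the mass. We admit such overloaded subspaces and show that it is their arrangement which matters. If their order complex is not contractible, then the measure is a cone-volume measure, under a regularity assumption that holds for all discrete measures outside finitely many hyperplanes of weights. For generic discrete measures we determine the signed number of solutions: it is one minus the Euler characteristic of the complex. In dimensions two and three, non-contractibility is necessary and sufficient for the solvability of all discrete measures with given support and given overloaded subspaces.
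\end{abstract}

\section{Introduction}\label{sec1}

Minkowski type problems ask for a convex set with a prescribed geometric measure. For the surface area measure, the answer is classical. For the cone-volume measure, which depends on the position of the origin, it is known only in part.

Let $K\subset\R^n$, $n\ge 2$, be a convex body (compact, convex, with interior points) that contains the origin $o$, possibly in its boundary. With the support function $h_K$ and the surface area measure $S_{n-1}(K,\cdot)$, the cone-volume measure of $K$ is
$$ V_K(\eta)=\frac1n\int_\eta h_K\,\D S_{n-1}(K,\cdot)$$
for Borel subsets $\eta$ of the unit sphere $\Sn$. Its total mass is the volume of $K$. The logarithmic Minkowski problem asks which measures $\mu$ are of this form. By homogeneity, we may restrict ourselves to probability measures. For a linear subspace $F$ we write $\mu(F):=\mu(F\cap\Sn)$ and define the {\em excess} of $F$ by
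$$ \ex_\mu(F):=\mu(F)-\frac{\dim F}{n}.$$
A subspace is {\em proper} if it is different from $\{o\}$ and $\R^n$.

The subspace concentration condition demands that $\ex_\mu(F)\le 0$ for all proper $F$, and that in the case of equality $\mu$ is concentrated on the union of $F$ and a complementary subspace. B\"or\"oczky, Lutwak, Yang and Zhang \cite{BLYZ13} proved that it characterizes the cone-volume measures of origin-symmetric bodies among the even measures. Chen, Li and Zhu \cite{CLZ19} showed that it is sufficient without symmetry. For discrete measures, after work of Stancu \cite{Sta02} and Zhu \cite{Zhu14}, B\"or\"oczky, Heged\H{u}s and Zhu \cite{BHZ16} found that it need only be imposed on the essential subspaces, namely those that are positively spanned by the support points lying in them. Once an essential subspace has positive excess, we know of no general existence theorem. Necessary conditions are given in \cite{BH15, LW26, Bau26}, quadrilaterals are treated in \cite{LLSX24}, and the solution sets of the discrete problem are studied in \cite{BCH26}.

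Our starting point is the corresponding problem for pseudo-cones with a given recession cone $C$. Schneider proved that every nonzero finite measure on the unit vectors in the interior of the dual cone of $C$ is a cone-volume measure \cite{Sch18}, and that finiteness characterizes suitably weighted cone-volume measures \cite{Sch24}. In \cite{Sch24} he stresses that no concentration condition appears. Now the normal vectors in question lie in an open hemisphere, so that they positively span no subspace. One is thus led to ask what exactly the essential subspaces obstruct in the case of convex bodies. We show that the answer is topological.

In the following, $\omega\subseteq\Sn$ is a closed set that is not contained in a closed hemisphere; it is the set of admissible normal vectors. For a subspace $F$ and $\varepsilon>0$, let $F^\varepsilon:=\{u\in\Sn:\dist(u,F)\le\varepsilon\}$.

\begin{definition}\label{D1}
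A proper subspace $F$ is {\em essential} for $\omega$ if to every $\varepsilon>0$ and every $x\in\R^n\setminus F^\perp$ there is $u\in\omega\cap F^\varepsilon$ with $\langle u,x\rangle>0$. It is {\em isolated} if $\omega\cap F^\varepsilon\subset F$ for some $\varepsilon>0$.
\end{definition}

An isolated subspace $F$ is essential if and only if $F=\pos(\omega\cap F)$. If $\omega$ is finite, then all proper subspaces are isolated, and we recover the notion of \cite{BHZ16}.

\begin{definition}\label{D2}
A Borel probability measure $\mu$ concentrated on $\omega$ is {\em regular} on $\omega$ if every essential subspace $F$ with $\ex_\mu(F)\ge 0$ is isolated and satisfies $\ex_\mu(F)>0$. These subspaces are then called {\em overloaded}. We denote by $\Lc(\mu,\omega)$ the set of overloaded subspaces, ordered by inclusion, and by $\Delta(\mu,\omega)$ its order complex, the simplicial complex whose simplices are the nonempty chains in $\Lc(\mu,\omega)$.
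\end{definition}

For finite $\omega$, regularity only excludes finitely many hyperplanes in the simplex of weights. The empty complex counts as not contractible.

\begin{theorem}\label{T1}
Let $\mu$ be regular on $\omega$. Then $\Lc(\mu,\omega)$ is finite. If $\Delta(\mu,\omega)$ is not contractible, then $\mu=V_K$ for a convex body $K$ which contains $o$ and whose surface area measure is concentrated on $\omega$.
\end{theorem}

The case of the empty complex contains the existence theorems with strict inequalities of \cite{CLZ19} (take $\omega=\Sn$) and of \cite{Zhu14, BHZ16} (take $\omega$ finite). Here is an example with a nonempty complex. Let $F_1,F_2$ be two planes in $\R^3$ through a unit vector $u_0$. For $i=1,2$, let $\omega_i\subset F_i\setminus\R u_0$ be a compact set of unit vectors that together with $u_0$ positively spans $F_i$, and let $\omega_3\subset{\mathbb S}^2\setminus(F_1\cup F_2)$ be compact. Give $u_0$ the mass $0.4$, and distribute the masses $0.28$, $0.28$, $0.04$ in any way over $\omega_1,\omega_2,\omega_3$. The overloaded subspaces are $F_1$ and $F_2$, so the complex consists of two points. Hence this measure is a cone-volume measure, although it violates the subspace concentration condition on two essential subspaces.

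The set $\omega$ may be larger than the support of $\mu$, and this freedom is useful.

\begin{corollary}\label{C1}
Let $\mu$ be a probability measure on $\Sn$ with finite support. If $\mu(\{u_0\})>1-1/n$ and $\mu(\{-u_0\})=0$ for some $u_0$, then $\mu$ is a cone-volume measure.
\end{corollary}

For discrete measures we can count the solutions. Let $U=\{u_1,\dots,u_N\}\subset\Sn$ positively span $\R^n$, and let $\gamma$ be a probability measure on $U$ with weights $\gamma_i>0$. A {\em solution} is a polytope $P$ with facet normals in $U$ and with $V_P=\gamma$; it contains $o$ in its interior. For $h\in(0,\infty)^N$ put
$$ P(h):=\{x\in\R^n:\langle x,u_i\rangle\le h_i \mbox{ for } i=1,\dots,N\}$$
and
\begin{equation}\label{1.1}
\Phi(h):=\sum_{i=1}^N\gamma_i\log h_i-\frac1n\log\vol P(h).
\end{equation}
The solutions are, up to dilation, the critical points of $\Phi$. We say that a solution has {\em index} $k$ if $\Phi$ is smooth near it and the Hessian has a one-dimensional kernel and $n+k$ negative eigenvalues. (The kernel comes from dilations, and translations always give $n$ negative directions.) By $\chi$ we denote the Euler characteristic and by $\tilde b_k$ the reduced Betti numbers, where $\tilde b_{-1}$ is $1$ for the empty complex and $0$ otherwise.

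\begin{theorem}\label{T2}
For almost every $\gamma$ there are only finitely many solutions, and each of them has an index $k\ge 0$. If $m_k$ is the number of solutions of index $k$ and $\Delta=\Delta(\gamma,U)$, then
$$ m_k\ge\tilde b_{k-1}(\Delta)\quad\mbox{for all }k,\qquad \sum_{k\ge0}(-1)^km_k=1-\chi(\Delta).$$
\end{theorem}

For symmetric sets of normals, this turns the subspace concentration condition into a necessary and sufficient condition, although neither the measure nor the polytopes are assumed to be symmetric.

\begin{corollary}\label{C2}
Let $U=-U$. For almost every $\gamma$, the number of solutions is odd if and only if $\gamma$ satisfies the subspace concentration condition.
\end{corollary}

In low dimensions, no better criterion can be stated in terms of the overloaded subspaces.

\begin{theorem}\label{T3}
Let $n\in\{2,3\}$, and let $\gamma$ be regular on $U$. The following are equivalent.
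\begin{enumerate}
\item[\rm(a)] Every regular measure $\gamma'$ with support $U$ and $\Lc(\gamma',U)=\Lc(\gamma,U)$ is a cone-volume measure.
\item[\rm(b)] $\Delta(\gamma,U)$ is not contractible.
\item[\rm(c)] No line is overloaded, and the number of overloaded planes is not equal to one.
\end{enumerate}
\end{theorem}

In high dimensions, the complex can be arbitrarily complicated.

\begin{theorem}\label{T4}
To every nonempty finite simplicial complex $\Gamma$ there are $n$, $U$ and a nonempty open set of regular measures $\gamma$ on $U$ for which $\Delta(\gamma,U)$ is homotopy equivalent to $\Gamma$.
\end{theorem}

These results are not a complete solution of the logarithmic Minkowski problem. If the complex is contractible, an individual measure may still be solvable. For instance, cut a small tip off a triangle, parallel to the base, and put $o$ close to the cut; then the line orthogonal to the base is overloaded. Such cases, and the measures that are not regular, remain undecided here.

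Several ideas in the proofs are borrowed. Maximization over the position of the origin was used by Chou and Wang \cite{CW06} and by Zhu \cite{Zhu14}. Lemma \ref{L2} is a version of the entropy estimate of \cite{BLYZ13, CLZ19}, and the use of the divergence theorem in Lemma \ref{L1} follows Henk and Linke \cite{HL14}. The cone complex in Lemma \ref{L4} is the positive Bergman fan of Ardila, Klivans and Williams \cite{AKW06}. To deduce existence and a degree formula from the topology of low sublevel sets is a strategy known from mean field and $Q$-curvature equations \cite{CL03, DM08, Mal08}. A different topological argument was applied to the supercritical $L_p$ Minkowski problem by Guang, Li and Wang \cite{GLW22}.

Section \ref{sec2} fixes the notation, and Section \ref{sec3} describes how polytopes with given normals can collapse. In Section \ref{sec4} we determine the low sublevel sets of $\Phi$. Theorem \ref{T2} is proved in Section \ref{sec5} and Theorem \ref{T1} in Section \ref{sec6}. The last section contains the proofs of Theorems \ref{T3} and \ref{T4}.

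\section{Preliminaries}\label{sec2}

We write $B^n$ for the unit ball, $\kappa_n$ for its volume and $\pi_F$ for the orthogonal projection to a subspace $F$. For the basic facts on convex bodies we refer to \cite{Sch14}.

For $h\in(0,\infty)^N$, let $v(h):=\vol P(h)$, and let $A_i(h)$ be the area of the facet of $P(h)$ with normal $u_i$, or zero if there is no such facet. The function $v$ is of class $C^1$, and
\begin{equation}\label{2.1}
\frac{\partial v}{\partial h_i}=A_i,\qquad \sum_i A_iu_i=o,\qquad \sum_i h_iA_i=nv.
\end{equation}
Each minimal linear dependence $\sum c_iu_i=o$ defines a hyperplane $\sum c_ih_i=0$; we call these finitely many hyperplanes {\em exceptional}. On each component of their complement, $P(h)$ has a fixed combinatorial type and its vertices are linear in $h$, so $v$ is a polynomial there. In particular, the functions $A_i$ are locally Lipschitz. The normalized cone volumes are
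$$ \hat\gamma_i(h):=\frac{h_iA_i(h)}{nv(h)}.$$

The order complex of a finite poset $\mathcal P$ is denoted by $\Delta(\mathcal P)$. The infinite cone over it is
$$ \Tc(\mathcal P):=\{t\in[0,\infty)^{\mathcal P}:\mbox{the support of $t$ is a chain}\}.$$
We use the following standard fact \cite[Cor. 10.12]{Bjo95}.
\begin{itemize}
\item[(P)] If $f:\mathcal P\to\mathcal P$ is order preserving and $f(p)\ge p$ for all $p$, then the inclusion of $\Delta(f(\mathcal P))$ into $\Delta(\mathcal P)$ is a homotopy equivalence.
\end{itemize}

\section{Collapsing polytopes}\label{sec3}

In this section, $(P_j)$ is a sequence of polytopes with facet normals in $\omega$ such that $o\in P_j$, $\vol P_j=1$ and ${\rm diam}\,P_j\to\infty$.

By John's theorem there are points $c_j$ and origin-symmetric ellipsoids $E_j$ with $c_j+E_j\subseteq P_j\subseteq c_j+nE_j$. Let $a_{j1}\le\dots\le a_{jn}$ be the semi-axes of $E_j$, and let $F_{jk}$ be the subspace spanned by the first $k$ axes. After passing to a subsequence, we can assume that $F_{jk}\to F_k$ for each $k$ and that each of the sequences
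$$ \lambda_{jk}:=\log(a_{j,k+1}/a_{jk}),\qquad k=1,\dots,n-1,$$
either is bounded or tends to infinity. In the second case we call $k$ a {\em gap}. There is at least one gap, since $a_{jn}\to\infty$ and $a_{j1}\cdots a_{jn}$ is bounded. For $u\in\Sn$, put $d_j(u):=h_{P_j}(u)-\langle c_j,u\rangle$. From $d_j\ge h_{E_j}$ we get
\begin{equation}\label{3.1}
d_j(u)\ge a_{j1},\qquad d_j(u)\ge a_{j,k+1}\dist(u,F_{jk}).
\end{equation}

\begin{lemma}\label{L1}
Let $k$ be a gap. Then $F_k$ is essential for $\omega$. If $F_k$ is isolated, then $V_{P_j}(F_k)\to k/n$.
\end{lemma}

\begin{proof}
Write $F=F_k$. For a unit vector $x$, let $r_j(x)$ be the largest number $r$ with $c_j+rx\in P_j$. The corresponding boundary point lies in a facet, with normal $u_j(x)\in\omega$, say. Then
\begin{equation}\label{3.2}
0<d_j(u_j(x))=r_j(x)\langle x,u_j(x)\rangle\le r_j(x),\qquad r_j(x)\,\|\pi_{F_{jk}}x\|\le na_{jk},
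\end{equation}
the last inequality because $r_j(x)x\in nE_j$. If $x\notin F^\perp$, then (\ref{3.1}) and (\ref{3.2}) give $\langle x,u_j(x)\rangle>0$ and $\dist(u_j(x),F_{jk})\to0$. Thus $F$ is essential.

Now suppose that $\omega\cap F^{2\varepsilon}\subset F$. For large $j$, (\ref{3.1}) yields
\begin{equation}\label{3.3}
d_j(u)\ge\varepsilon a_{j,k+1}\quad\mbox{for all }u\in\omega\setminus F.
\end{equation}
Also for large $j$, all unit vectors $x\in F$ satisfy $r_j(x)\le 2na_{jk}<\varepsilon a_{j,k+1}$, and hence $u_j(x)\in F$. Let $y\in P_j$, and write $\pi_F(y-c_j)=sx$ with $s\ge0$ and a unit vector $x\in F$. Then
$$ s\langle x,u_j(x)\rangle=\langle y-c_j,u_j(x)\rangle\le d_j(u_j(x))=r_j(x)\langle x,u_j(x)\rangle,$$
so $s\le 2na_{jk}$. Since $o\in P_j$, it follows that $\|\pi_Fy\|\le4na_{jk}$ for all $y\in P_j$.

We apply the divergence theorem on $P_j$ to the field $y\mapsto\pi_Fy$, which has divergence $k$. The facets with normals in $F$ contribute $nV_{P_j}(F)$. The other facets have total area at most $n/(\varepsilon a_{j,k+1})$, by (\ref{3.3}) and $\int d_j\,\D S_{n-1}(P_j,\cdot)=n$. Therefore
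$$ |k-nV_{P_j}(F)|\le\frac{4n^2a_{jk}}{\varepsilon a_{j,k+1}}\to0. \qedhere$$
\end{proof}

\begin{lemma}\label{L2}
Let $\mu_j\to\mu$ be weakly convergent probability measures on $\Sn$. If $\ex_\mu(F_k)<0$ for every gap $k$, then $\int\log d_j\,\D\mu_j\to\infty$.
\end{lemma}

\begin{proof}
Choose $\varepsilon\in(0,1)$ with $\mu(F_k^{2\varepsilon})<k/n-\varepsilon$ for all gaps $k$. Since these sets are closed, the same inequalities hold for $\mu_j$ if $j$ is large. For large $j$ and all $u\in\Sn$ we have
$$ \log d_j(u)\ge\log(\varepsilon a_{j1})+\sum_{k\ {\rm gap},\ u\notin F_k^{2\varepsilon}}\lambda_{jk}.$$
This follows from (\ref{3.1}), applied with the largest $k$ occurring in the sum. Integration gives
$$ \int\log d_j\,\D\mu_j\ge\log(\varepsilon a_{j1})+\sum_{k\ {\rm gap}}\Big(1-\frac kn+\varepsilon\Big)\lambda_{jk}.$$
On the other hand, $\log a_{j1}+\sum_{k=1}^{n-1}(1-k/n)\lambda_{jk}=\frac1n\log(a_{j1}\cdots a_{jn})$ is bounded, and so are the $\lambda_{jk}$ for which $k$ is not a gap. Thus the integral is at least $\varepsilon\sum_{k\ {\rm gap}}\lambda_{jk}-O(1)$.
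\end{proof}

\section{Properties of the discrete functional}\label{sec4}

In this section we fix $U$ and a regular measure $\gamma$ on $U$ with positive weights, and we write $\Lc=\Lc(\gamma,U)$. On $(0,\infty)^N$ we use the coordinates $\log h_i$ and, in these coordinates, the scalar product $(y,y')=\sum\gamma_iy_iy_i'$. By (\ref{2.1}), the gradient of $\Phi$ is the locally Lipschitz field $g$ with
$$ g_i(h)=1-\hat\gamma_i(h)/\gamma_i.$$
We remove translations and dilations by restricting $\Phi$ to
$$ M:=\Big\{h\in(0,\infty)^N:\ \sum_i\frac{\gamma_i}{h_i}u_i=o,\ \sum_i\gamma_i\log h_i=0\Big\}.$$
The map that sends $h$ to the normalized vector $(\gamma_i/h_i)_i$ is a diffeomorphism from $M$ onto the relative interior of the polytope
$$ Q:=\Big\{z\in[0,\infty)^N:\ \sum_i z_iu_i=o,\ \sum_i z_i=1\Big\}.$$
Thus $M$ is a contractible submanifold. It is closed in $(0,\infty)^N$ and hence complete. In logarithmic coordinates, its tangent space at $h$ is
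\begin{equation}\label{4.1}
T_hM=\Big\{y\in\R^N:\ \sum_i\frac{\gamma_iy_i}{h_i}u_i=o,\ \sum_i\gamma_iy_i=0\Big\}.
\end{equation}
We put $M^a:=\{h\in M:\Phi(h)\le a\}$ and $M^\infty:=M$.

\begin{lemma}\label{L3}
{\rm(a)} The field $g$ is tangent to $M$. The map $h\mapsto v(h)^{-1/n}P(h)$ is a bijection from the critical points of $\Phi|_M$ onto the solutions.

\noindent{\rm(b)} Outside some compact subset of $M$, the norm of $g$ has a positive lower bound.

\noindent{\rm(c)} If $a<a'\le\infty$ and $\Phi|_M$ has no critical value in $[a,a']$, then $M^a$ is a deformation retract of $M^{a'}$.
\end{lemma}

\begin{proof}
(a) For $h\in M$, the vector $g(h)$ satisfies both equations in (\ref{4.1}), by (\ref{2.1}). So the critical points of $\Phi|_M$ are the points of $M$ with $\hat\gamma(h)=\gamma$. Conversely, if $P$ is a solution, then $\sum\gamma_iu_i/h_P(u_i)=o$ by (\ref{2.1}), so exactly one dilate of its vector of support numbers lies in $M$.

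(b) Otherwise there are points $h^j\in M$ that leave every compact set and satisfy $\hat\gamma(h^j)\to\gamma$. Let $P_j$ be the dilate of $P(h^j)$ of volume $1$. For large $j$, all $u_i$ are facet normals of $P_j$, so the support numbers of $P_j$ are proportional to $h^j$. If a subsequence of $(P_j)$ is bounded, then its support numbers and facet areas are bounded above. Since their products tend to $n\gamma_i>0$, the support numbers are also bounded away from zero. Then the corresponding $h^j$ stay in a compact set, a contradiction. Hence ${\rm diam}\,P_j\to\infty$. Lemma \ref{L1} now yields an essential subspace of excess zero, which contradicts the regularity of $\gamma$.

(c) By (b), the norm of $g$ has a positive lower bound on $\{a\le\Phi\le a'\}\cap M$. Let each point $h$ of this set follow the field $-g/(g,g)$ for the time $\Phi(h)-a$.
\end{proof}

Next we show that $\Phi|_M$ differs by a bounded amount from a piecewise linear function. Let $\Cc$ be the set of those supports $S$ of points of $Q$ that are different from $[N]:=\{1,\dots,N\}$. Ordered by inclusion, it is the poset of nonempty proper faces of $Q$. For $S\in\Cc$ put
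$$ \rk S:=\dim\lin\{u_i:i\in S\},\qquad c(S):=\sum_{i\in S}\gamma_i-\frac{\rk S}{n}.$$

\begin{lemma}\label{L4}
There are a constant $b$ and a homeomorphism $\tau:\Tc(\Cc)\to M$ such that $\tau(t)$ is a dilate of a vector $\tilde h(t)$, depending continuously on $t$, with
\begin{equation}\label{4.2}
\Big|\log\tilde h_i(t)+\sum_{S\ni i}t_S\Big|\le b\quad\mbox{for all }i,\qquad \Big|\Phi(\tau(t))+\sum_{S\in\Cc}c(S)t_S\Big|\le b.
\end{equation}
\end{lemma}

\begin{proof}
For each $S\in\Cc\cup\{[N]\}$ choose $z^S\in Q$ with support $S$. Let $t\in\Tc(\Cc)$ be supported by the chain $S_1\subset\dots\subset S_r$. Put $\Lambda_k:=\exp(t_{S_k}+\dots+t_{S_r})$, $\Lambda_{r+1}:=1$, and
$$ z(t):=z^{[N]}+\sum_{k=1}^r(\Lambda_k-\Lambda_{k+1})z^{S_k}.$$
Members $S$ of the chain with $t_S=0$ have no effect on $z(t)$. For a fixed chain, the passage from the $t_{S_k}$ to the coefficients $\Lambda_k-\Lambda_{k+1}$ is a homeomorphism of $[0,\infty)^r$ that preserves the faces. The points $z^S$ are the vertices of a barycentric subdivision of $Q$. Therefore $t\mapsto z(t)/\sum_iz_i(t)$ is a homeomorphism from $\Tc(\Cc)$ onto the relative interior of $Q$. We put $\tilde h_i(t):=\gamma_i/z_i(t)$ and let $\tau(t)$ be the dilate of $\tilde h(t)$ that lies in $M$.

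Below, $O(1)$ denotes terms that are bounded independently of $t$. Let $S_0:=\emptyset$ and $S_{r+1}:=[N]$. If $i\in S_k\setminus S_{k-1}$, then $z_i(t)/\Lambda_k$ is a convex combination of positive coordinates of the points $z^S$. Hence
\begin{equation}\label{4.3}
\log z_i(t)=\sum_{S\ni i}t_S+O(1),
\end{equation}
which is the first estimate.

Write $z=z(t)$. A point $x$ lies in $P(\tilde h(t))$ if and only if $z_i\langle x,u_i\rangle\le\gamma_i$ for all $i$. These $N$ numbers have sum zero, so each of them is then at least $-1$. Thus
$$ (\min_i\gamma_i)\,D\subseteq P(\tilde h(t))\subseteq D:=\{x:|\langle x,z_iu_i\rangle|\le1\mbox{ for all }i\}.$$
Let $I\subset[N]$ be a set of $n$ indices for which $\delta_I:=|\det(z_iu_i:i\in I)|$ is maximal, and let $D_I$ be the parallelepiped defined by the inequalities with $i\in I$. By Cramer's rule, every $z_lu_l$ is a combination of the $z_iu_i$, $i\in I$, with coefficients in $[-1,1]$. So $n^{-1}D_I\subseteq D\subseteq D_I$, and $\vol D_I=2^n/\delta_I$. With (\ref{4.3}) we obtain
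$$ -\log v(\tilde h(t))=\max_J\sum_St_S|J\cap S|+O(1)=\sum_St_S\rk S+O(1),$$
where $J$ runs through the index sets of bases contained in $U$. The second equality holds since $|J\cap S|\le\rk S$, and since successive extension yields a basis with equality for all members of a chain. Inserting this and (\ref{4.3}) into (\ref{1.1}), we get the second estimate.
\end{proof}

Let $\Cc_+:=\{S\in\Cc:c(S)>0\}$. We identify $F\in\Lc$ with the set $\{i:u_i\in F\}$. This set belongs to $\Cc_+$, and its value of $c$ is $\ex_\gamma(F)$. Conversely, if $S\in\Cc_+$, then $\rk S<n$, and the vectors $u_i$, $i\in S$, positively span a subspace of excess at least $c(S)$. Assigning this subspace to $S$, we obtain a map $\Cc_+\to\Cc_+$ as in (P), with image $\Lc$. Consequently,
\begin{equation}\label{4.4}
\mbox{the inclusion }\Delta(\Lc)\subseteq\Delta(\Cc_+)\mbox{ is a homotopy equivalence.}
\end{equation}
For $T>0$, the set
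$$ \Sigma_T:=\Big\{t\in\Tc(\Lc):\ \sum_{F\in\Lc}\ex_\gamma(F)\,t_F=T\Big\}\subset\Tc(\Cc)$$
is homeomorphic to $\Delta(\Lc)$.

\begin{lemma}\label{L5}
If $-a$ is sufficiently large and $T\ge b-a$, then $\tau$ restricts to a homotopy equivalence $\Sigma_T\to M^a$.
\end{lemma}

\begin{proof}
For $s>0$ let $Y_s:=\{t\in\Tc(\Cc):\sum c(S)t_S\ge s\}$. Shrinking the coordinates $t_S$ with $c(S)\le0$ linearly to zero, we retract $Y_s$ by deformation onto $Y_s\cap\Tc(\Cc_+)$, which is homeomorphic to $\Delta(\Cc_+)\times[s,\infty)$. By (\ref{4.4}), the inclusion $\Sigma_T\subset Y_s$ is a homotopy equivalence for $T\ge s$. Hence all inclusions between the sets $Y_s$ are homotopy equivalences.

By Lemma \ref{L3}(b), the critical values of $\Phi|_M$ are bounded. Let $a<-b$ be such that they all exceed $a+2b$. By (\ref{4.2}),
$$ \tau(Y_{b-a})\subseteq M^a\subseteq\tau(Y_{-b-a})\subseteq M^{a+2b}.$$
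The composition of the first two inclusions is a homotopy equivalence. By Lemma \ref{L3}(c), so is the composition of the last two. Thus the middle inclusion has a left and a right homotopy inverse. It is therefore a homotopy equivalence, and then so is the first one.
\end{proof}

\section{Proof of Theorem \ref{T2}}\label{sec5}

The map $\hat\gamma$ is invariant under dilations, so we can regard it as a map between two simplices of dimension $N-1$. It is locally Lipschitz, and it is smooth outside the exceptional hyperplanes. The images of these hyperplanes are null sets, and by Sard's theorem so is the set of critical values of the smooth part. The measures that are not regular form a further null set. Let $\gamma$ have positive weights and lie in none of these sets.

Let $h\in M$ be a critical point. Then $\Phi$ is smooth near $h$. In logarithmic coordinates, its Hessian is represented by the self-adjoint operator $Dg(h)$, whose kernel is spanned by ${\bf 1}=(1,\dots,1)$. By (\ref{4.1}) we have the orthogonal decomposition
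$$ \R^N=T_hM\oplus\R{\bf 1}\oplus W,\qquad W:=\{(\langle\xi,u_i\rangle/h_i)_i:\xi\in\R^n\}.$$
Since $g$ is tangent to $M$ and $g(h)=0$, the operator $Dg(h)$ preserves $T_hM$, and hence also $W$. The space $W$ is tangent to the family of translates of $P(h)$. Along this family the volume is constant, so the Hessian takes the value $-\sum\gamma_i\langle\xi,u_i\rangle^2/h_i^2$ there and is negative definite on $W$. It follows that $h$ is a nondegenerate critical point of $\Phi|_M$ and that its Morse index is the index of the corresponding solution. By Lemma \ref{L3}(b), there are only finitely many critical points.

Choose $a$ as in Lemma \ref{L5} and below all critical values, and choose $a'>a$ above them. By Lemma \ref{L3}(c), $M^{a'}$ is contractible. The long exact sequence and Lemma \ref{L5} give, with rational coefficients,
$$ H_k(M^{a'},M^a)\cong\tilde H_{k-1}(\Delta).$$
We now use the Morse relations \cite[Ch. 8]{MW89}. They apply to a $C^1$ function with locally Lipschitz gradient on a complete manifold, if it satisfies the Palais--Smale condition and has isolated critical points. Here the Palais--Smale condition follows from Lemma \ref{L3}(b). Since the function is smooth and nondegenerate at the critical points, the relations state that
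$$ \sum_km_ks^k=\sum_k\dim H_k(M^{a'},M^a)\,s^k+(1+s)q(s),$$
with a polynomial $q$ with nonnegative coefficients. Comparing coefficients and putting $s=-1$, we obtain the two assertions. \hfill$\Box$

\vspace{2mm}

For Corollary \ref{C2}, and later for Theorem \ref{T3}, we need a criterion for contractibility.

\begin{lemma}\label{L6}
Let $\gamma$ be regular on $U$. If some $F_0\in\Lc(\gamma,U)$ satisfies $\ex_\gamma(G)\le\ex_\gamma(F_0)$ for all subspaces $G\subseteq F_0$, then $\Delta(\gamma,U)$ is contractible.
\end{lemma}

\begin{proof}
Let $F$ be overloaded. Then $F+F_0$ is positively spanned by vectors of $U$, and
$$ \ex_\gamma(F+F_0)\ge\ex_\gamma(F)+\ex_\gamma(F_0)-\ex_\gamma(F\cap F_0)\ge\ex_\gamma(F)>0.$$
In particular, $F+F_0\ne\R^n$, so this subspace is overloaded. Thus (P) applies to the map $F\mapsto F+F_0$. Its image has the least element $F_0$, so the order complex of the image is a cone.
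\end{proof}

\noindent{\em Proof of Corollary} \ref{C2}.
Let $\gamma$ be as in the proof of Theorem \ref{T2}. Since $U=-U$, every proper subspace spanned by vectors of $U$ is essential. Replacing a subspace $G$ by $\lin(U\cap G)$ does not decrease the excess. Hence, if $\Lc(\gamma,U)$ is empty, then all proper subspaces have negative excess, and $1-\chi(\Delta)=1$. Otherwise the subspace concentration condition fails, an overloaded subspace of maximal excess satisfies the assumption of Lemma \ref{L6}, and $1-\chi(\Delta)=0$. By Theorem \ref{T2}, the number of solutions has the parity of $1-\chi(\Delta)$. \hfill$\Box$

\section{Sufficiency of non-contractibility}\label{sec6}

We prove Theorem \ref{T1} in two steps. The first treats discrete measures and provides a bound that does not depend on the number of normals or on the weights. The second is an approximation argument.

\begin{lemma}\label{L7}
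Let $\gamma$ be regular on $U$, with positive weights, and suppose that $\Delta(\gamma,U)$ is not contractible. Let $R$ be such that $B^n\cap F\subseteq R\conv(U\cap F)$ for all $F\in\Lc(\gamma,U)\cup\{\R^n\}$, and put
$$ \beta:=\log(1+R)-\frac1n\log\kappa_n.$$
Then there is a solution $P$ with
\begin{equation}\label{6.1}
\sum_i\gamma_i\log\big(h_P(u_i)-\langle\xi,u_i\rangle\big)\le\beta\quad\mbox{for all }\xi\in{\rm int}\,P.
\end{equation}
\end{lemma}

\begin{proof}
We use the notation of Section \ref{sec4}. For $h\in(0,\infty)^N$, the function
$$\xi\mapsto\sum_i\gamma_i\log(h_i-\langle\xi,u_i\rangle)$$
is strictly concave on ${\rm int}\,P(h)$ and tends to $-\infty$ at the boundary. Its maximum point $\xi(h)$ depends continuously on $h$ and is characterized by $\sum\gamma_iu_i/(h_i-\langle\xi,u_i\rangle)=o$. Hence a unique dilate $\rho(h)$ of the vector $(h_i-\langle\xi(h),u_i\rangle)_i$ lies in $M$. The map $\rho$ is continuous. If a dilate of $h$ lies in $M$, then $\xi(h)=o$, and $\rho(h)$ is this dilate. In particular, for (\ref{6.1}) it suffices to find a critical point of $\Phi|_M$ in $M^\beta$.

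For $t\in\Tc(\Lc)$ define $h^t_i:=\exp(-\sum_{F\ni u_i}t_F)$. We claim that for $\theta\ge0$,
\begin{equation}\label{6.2}
\max_i|\log(h_i/h_i^t)|\le\theta\quad\Longrightarrow\quad\Phi(\rho(h))\le\beta+2\theta-\sum_{F\in\Lc}\ex_\gamma(F)\,t_F.
\end{equation}
Let $t$ be supported by the chain $F_1\subset\dots\subset F_r$, and put $F_0:=\{o\}$ and $F_{r+1}:=\R^n$. Let $s_k:=\exp(-t_{F_k}-\dots-t_{F_r})$ and $s_{r+1}:=1$. Then $s_k$ increases with $k$, and $h_i^t=s_k$ for $u_i\in F_k\setminus F_{k-1}$. The ellipsoid with semi-axes $e^{-\theta}s_k$ in $F_k\cap F_{k-1}^\perp$, $k=1,\dots,r+1$, is contained in $P(h)$. Therefore
$$ \log v(h)\ge\log\kappa_n-n\theta-\sum_Ft_F\dim F.$$
If $\xi\in P(h)$, then $\langle\xi,u\rangle\le e^\theta s_k$ for all $u\in U\cap F_k$. For $u_i\in F_k\setminus F_{k-1}$ we have $-u_i\in R\conv(U\cap F_k)$, and thus
$$ h_i-\langle\xi,u_i\rangle\le(1+R)e^\theta h_i^t.$$
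These two estimates give (\ref{6.2}).

Suppose now that $M^\beta$ contains no critical point. Choose $a<\beta$ as in Lemma \ref{L5}, and let $T\ge\max\{b-a,2b\}$. By Lemmas \ref{L3}(c) and \ref{L5}, the map $\tau:\Sigma_T\to M^\beta$ is a homotopy equivalence. Since $\rho(h^0)\in M^\beta$ by (\ref{6.2}), the set $\Sigma_T$ is not empty. For $t\in\Sigma_T$ and $s\in[0,1]$, consider first
$$ \rho\big((\tilde h_i(t)^{1-s}(h_i^t)^s)_i\big),\qquad\mbox{and then}\qquad\rho\big(h^{(1-s)t}\big).$$
Together, these two homotopies deform $\tau|_{\Sigma_T}$ into a constant map. Both take their values in $M^\beta$: the first by (\ref{4.2}) and (\ref{6.2}) with $\theta=b$, the second by (\ref{6.2}) with $\theta=0$. So the homotopy equivalence $\tau:\Sigma_T\to M^\beta$ is null-homotopic, and $\Sigma_T$ is contractible. This is a contradiction.
\end{proof}

For the second step, let $\mu$ be regular on $\omega$ and $\Lc:=\Lc(\mu,\omega)$.

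\begin{lemma}\label{L8}
Let $\mu_j\to\mu$ be weakly convergent probability measures on $\omega$. Let $G_j$ be proper subspaces with $G_j=\pos(\omega\cap G_j)$ and $\ex_{\mu_j}(G_j)\ge0$. Then infinitely many $G_j$ are equal to one and the same member of $\Lc$.
\end{lemma}

\begin{proof}
We may assume that the $G_j$ have the same dimension and converge to a subspace $G$. Let $\varepsilon>0$ and $x\notin G^\perp$. For large $j$ we have $G_j\cap\Sn\subset G^\varepsilon$ and $x\notin G_j^\perp$, so some $u\in\omega\cap G^\varepsilon$ satisfies $\langle u,x\rangle>0$. Thus $G$ is essential. Further,
$$ \mu(G^\varepsilon)\ge\limsup_{j\to\infty}\mu_j(G^\varepsilon)\ge\frac{\dim G}{n}$$
for all $\varepsilon>0$, hence $\ex_\mu(G)\ge0$. By regularity, $G\in\Lc$, and $G$ is isolated. For large $j$ it follows that $\omega\cap G_j\subset G$, and therefore $G_j=G$.
\end{proof}

\noindent{\em Proof of Theorem} \ref{T1}.
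Lemma \ref{L8} with $\mu_j=\mu$ shows that there is no infinite sequence of distinct members of $\Lc$. So $\Lc$ is finite. Assume that $\Delta(\mu,\omega)$ is not contractible.

Choose a finite set $U_0\subseteq\omega$ and a number $R$ with $B^n\cap F\subseteq R\conv(U_0\cap F)$ for all $F\in\Lc\cup\{\R^n\}$. Then choose probability measures $\mu_j$ with finite supports $U_j$, where $U_0\subseteq U_j\subseteq\omega$, that converge weakly to $\mu$. For $F\in\Lc$, the set $\omega\cap F$ is open and closed in $\omega$, hence
\begin{equation}\label{6.3}
\mu_j(F)\to\mu(F)>\frac{\dim F}{n}.
\end{equation}
Thus, for large $j$, every member of $\Lc$ is essential for $U_j$ and has positive excess for $\mu_j$. By Lemma \ref{L8}, for large $j$ all other subspaces that are essential for $U_j$ have negative excess. So $\mu_j$ is regular on $U_j$, and $\Lc(\mu_j,U_j)=\Lc$. Lemma \ref{L7} provides polytopes $P_j$ with facet normals in $\omega$ and $V_{P_j}=\mu_j$ that satisfy (\ref{6.1}), with $\beta$ independent of $j$. They have volume $1$.

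Suppose that the sequence $(P_j)$ is unbounded. Then a subsequence is as in Section \ref{sec3}. By Lemma \ref{L1}, $F_k$ is essential for every gap $k$. If $\ex_\mu(F_k)\ge0$ for some gap, then $F_k\in\Lc$ is isolated, and Lemma \ref{L1} gives $\mu_j(F_k)\to k/n$, contrary to (\ref{6.3}). Hence $\ex_\mu(F_k)<0$ for all gaps. But then Lemma \ref{L2} contradicts (\ref{6.1}) with $\xi=c_j$.

So the sequence is bounded, and by the Blaschke selection theorem a subsequence converges to a compact convex set $K$. It has volume $1$ and contains $o$. The support functions converge uniformly and the surface area measures converge weakly. Therefore $V_K=\mu$, and $S_{n-1}(K,\cdot)$ is concentrated on $\omega$. \hfill$\Box$

\vspace{2mm}

\noindent{\em Proof of Corollary} \ref{C1}.
Choose a finite set $U\subset\Sn\setminus\{-u_0\}$ that contains the support of $\mu$ and positively spans $\R^n$. A proper subspace has positive excess if it contains $u_0$, and negative excess otherwise. So $\mu$ is regular on $U$ and on every larger finite set, and the overloaded subspaces are the essential subspaces through $u_0$. If $\Lc(\mu,U)$ is empty, which is always the case for $n=2$, then Theorem \ref{T1} applies.

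Otherwise, choose vectors $w_1,\dots,w_{n-1}$ with sum $-u_0$ such that:
\begin{itemize}
\item[(i)] no $w_i$ lies in a subspace different from $\R^n$ that is spanned by vectors of $U$ and at most $n-3$ of the other $w_l$;
\item[(ii)] $H:=\lin\{w_1,\dots,w_{n-1}\}$ is a hyperplane, and $H\cap U=\{u_0\}$.
\end{itemize}
Almost every choice has these properties, since any $n-2$ of the $w_l$ can serve as free parameters. Let $\omega$ consist of $U$ and the directions of the $w_l$. Then $H$ is essential for $\omega$. If an essential subspace contains some $w_i$, then $w_i$ is a linear combination of the other vectors of $\omega$ in this subspace. By (i), the subspace contains all the $w_l$ and so equals $H$. Hence $\Lc(\mu,\omega)=\Lc(\mu,U)\cup\{H\}$. By (ii), $H$ is comparable with no member of $\Lc(\mu,U)$. Thus $\Delta(\mu,\omega)$ is disconnected, and Theorem \ref{T1} applies again. \hfill$\Box$

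\section{Proofs of Theorems \ref{T3} and \ref{T4}}\label{sec7}

We need two necessary conditions. The first is a weak form of an inequality in \cite{BH15}. The second follows from a known bound for bodies with centroid at the origin, see \cite{FHK23}. We include the short proofs.

\begin{lemma}\label{L9}
Let $K$ be a convex body of volume $1$ with $o\in K$.

\noindent{\rm(a)} For $u\in\Sn$ we have $2n\sqrt{V_K(\{u\})V_K(\{-u\})}\le1$.

\noindent{\rm(b)} If $v_1,\dots,v_m\in\Sn$ have a vanishing linear combination with positive coefficients, then $V_K(\{v_i\})\le1/(n+1)$ for some $i$.
\end{lemma}

\begin{proof}
For $u\in\Sn$, let $w=h_K(u)+h_K(-u)$, and let $f(s)$ be the area of the section of $K$ orthogonal to $u$ at depth $s\in[0,w]$ below the supporting hyperplane with normal $u$. By Brunn's theorem, $f^{1/(n-1)}$ is concave on $[0,w]$.

(a) We may assume that $f(0)f(w)>0$. Since $f$ is log-concave, Jensen's inequality gives $1=\int f\ge w\sqrt{f(0)f(w)}$. Now use $w\ge2\sqrt{h_K(u)h_K(-u)}$.

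(b) Let $p$ be the centroid of $K$. Some $u=v_i$ satisfies $\langle p,u\rangle\le0$, and we may assume that $f(0)>0$. Put $w_0:=n/f(0)$ and $f_0(s):=f(0)(1-s/w_0)^{n-1}$ on $[0,w_0]$. Since $K$ contains a pyramid with base area $f(0)$ and height $w$, we have $w\le w_0$; we extend $f$ by zero. The functions $f$ and $f_0$ have integral $1$, and by concavity $f-f_0$ is first nonnegative and then nonpositive. Hence
$$ h_K(u)\le h_K(u)-\langle p,u\rangle=\int sf(s)\,\D s\le\int sf_0(s)\,\D s=\frac{w_0}{n+1}.$$
This gives $V_K(\{u\})=h_K(u)f(0)/n\le1/(n+1)$.
\end{proof}

\noindent{\em Proof of Theorem} \ref{T3}.
If a line is overloaded, then $\Delta(\gamma,U)$ is contractible by Lemma \ref{L6}. Otherwise the complex is a finite set of points, one for each overloaded plane. So (b) and (c) are equivalent. By Theorem \ref{T1}, (b) implies (a). It remains to show that (a) fails if (c) fails.

Suppose that the line $\R u$ is overloaded. Define $\gamma'$ by replacing the weights of $u$ and $-u$ by their mean. This does not change the mass of any subspace. The new weights exceed $1/(2n)$, so $\gamma'$ is not a cone-volume measure, by Lemma \ref{L9}(a).

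Now suppose that $n=3$ and that a plane $F$ is the only overloaded subspace. The set $U\cap F$ positively spans $F$. It does not consist of two antipodal pairs, since one of them would have mass greater than $1/3$. Therefore it contains three vectors $v_1,v_2,v_3$ that positively span $F$. Define $\gamma'$ by giving each $v_i$ the weight $0.3$ and all other vectors of $U$ positive weights with sum $0.1$, in such a way that those in $F$ receive at most $0.01$ altogether. Then $\gamma'(F)\ge0.9$, every line has mass at most $0.31$, and every other plane has mass at most $0.4$. So $\gamma'$ is regular, and $\Lc(\gamma',U)=\{F\}$. Since $0.3>1/4$, Lemma \ref{L9}(b) shows that $\gamma'$ is not a cone-volume measure. \hfill$\Box$

\vspace{2mm}

\noindent{\em Proof of Theorem} \ref{T4}.
We regard $\Gamma$ as a subcomplex of the boundary of a $d$-simplex, $d\ge1$. Let $Q_0$ be the $d$-dimensional permutohedron. It is a simple polytope whose facets correspond to the nonempty proper faces of the simplex, and a set of facets has a common point if and only if these faces form a chain. We mark the facets that correspond to faces of $\Gamma$ and denote their union by $X$. Their nerve is the barycentric subdivision of $\Gamma$. By the nerve theorem \cite[Thm. 10.6]{Bjo95}, $X$ is homotopy equivalent to $\Gamma$.

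Place $Q_0$ in an affine hyperplane of $\R^{d+1}$ that misses the origin. We form a list $l_1,\dots,l_N$ of nonzero linear functions on $\R^{d+1}$ that are nonnegative on $Q_0$. It begins with $d+3$ functions that are positive on $Q_0$ and of which any $d+1$ are linearly independent. Further, for each facet it contains a function vanishing on that facet, listed twice if the facet is marked and once otherwise. Put
$$ L:=\{(l_i(y))_i:y\in\R^{d+1}\}\subset\R^N,\qquad n:=N-d-1,$$
and let $w_1,\dots,w_N$ be the images of the standard basis vectors in $\R^N/L\cong\R^n$. The space of linear dependences among the $w_i$ is $L$. It contains a positive vector, and each of its nonzero vectors has at least three nonzero coordinates. So the vectors $u_i:=w_i/\|w_i\|$ are well defined and distinct, and they form a set $U$ that positively spans $\R^n$.

The nonnegative vectors in $L$ correspond to the points of the cone over $Q_0$. Hence $\Cc$ consists of the sets
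$$ S(G):=\{i:l_i\mbox{ does not vanish identically on }G\},$$
where $G$ is a nonempty proper face of $Q_0$. The dependences supported in $S(G)$ form a space of dimension $\dim G+1$. Therefore
$$ n-\rk S(G)=(N-|S(G)|)-(d-\dim G).$$
Since $Q_0$ is simple, this is the number of marked facets containing $G$.

Let $\gamma$ have positive weights and satisfy $\gamma_1>1-1/n$. Every $S(G)$ contains the index $1$. So every essential subspace contains $u_1$, and $\gamma$ is regular. Moreover, $c(S(G))>0$ if and only if $\rk S(G)<n$, that is, if and only if $G\subseteq X$. Thus $\Delta(\Cc_+)$ is the barycentric subdivision of $X$, and (\ref{4.4}) completes the proof. \hfill$\Box$

\end{document}
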